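# The limit shape and arctic curve of the colored domain-wall vertex model for 0 < t < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Di Francesco and Keating found the arctic curve of a colored vertex model with domain-wall boundary conditions at $t=0$, where the model maps to free fermions. We treat the interacting range $0<t<1$. We compute the surface tension exactly and prove that there is a unique limit shape for every exit distribution and every area weight. For equally spaced exits, including domain-wall boundary conditions, we determine the limit shape and the arctic curve from one linear Dirichlet problem. Unlike at $t=0$, the liquid region meets the west wall along a segment, and the curve is non-algebraic for all but countably many $t$.

## 1. Introduction and results

### 1.1 The model

Fix $0<t<1$ and put $\ell=\log(1/t)$. Consider north-east paths on a grid with $n$ rows and $A_n$ columns. One path enters each row from the west. All paths exit through the north side, and the number $b_n(i)$ exiting in the first $i$ columns is prescribed. Paths may share edges. A vertex with $n_N$ paths on its north edge and $n_E$ on its east edge has weight
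$$\binom{n_N+n_E}{n_E}_t\,t^{\binom{n_E}{2}}.$$
The *weight* of a configuration is the product of its vertex weights. Its probability is $Z_n^{-1}\cdot\text{weight}\cdot q^{\mathrm{Area}/n}$, where $q>0$ and Area is the sum of the areas between the paths and the west side.

This is the colorblind model of [DK]. By [DK, Lemma 2.4], it is the law of the colored model with free exit coloring once the colors are forgotten. Domain-wall boundary conditions (DWBC) are $A_n=n$ and $b_n(i)=i$.

Index the faces by $(i,k)$, with $i$ increasing eastward and **$k$ increasing southward**. Let $H(i,k)$ be the number of paths separating the face from the north-west corner. Configurations correspond to integer functions $H$, nondecreasing in both variables, with
$$H(0,k)=k,\qquad H(i,0)=b_n(i),\qquad H(i,n)=H(A_n,k)=n .$$
Set $H=n$ east of the grid.

We assume that $A_n/n\to A\in(0,\infty)$ and that $b_n(\lfloor nx\rfloor)/n\to b(x)$ for a.e. $x\in(0,A)$. The distribution function $b$ is the inverse of the function $\alpha$ of [DK]. Gaps and atoms are allowed. On $\Omega=(0,A)\times(0,1)$ put $h_n(x,y)=H(\lceil nx\rceil,\lceil ny\rceil)/n$.

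### 1.2 Previous results

The main theorem of [DK] (Theorem 3.2 there) gives the south-east and south-west arcs of the arctic curve at $t=0$. It uses the tangent method and a bijection with non-intersecting paths. Through that bijection, the rigorous theory of lozenge tilings [CKP, DM] also applies at $t=0$. For $0<t<1$, [DK] gives simulations and leaves the problem open (§5.3). I know of no later limit shape theorem, and no predicted arctic curve, for any $t$ in this range.

For other interacting models, de Gier, Kenyon and Watson [GKW] found the limit shapes of the five-vertex model, and Aggarwal [A] proved the arctic curve of square ice. Recently Bufetov and Obukhov [BO] determined the limit shape of square ice with DWBC, and Bufetov [B] announced extensions to other six-vertex weights. These results do not cover the present model. In particular, [BO] uses the variational principle of [LT] for Lipschitz, stochastically monotone height functions, whereas our height increments are unbounded.

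### 1.3 The surface tension and the general theorem

Let $P(\theta)=(1-t^2)/(1-2t\cos\theta+t^2)$. For $0\le Q<\pi$, let $\rho$ solve
$$2\pi\rho(\theta)=1+\int_{-Q}^{Q}P(\theta-\theta')\rho(\theta')\,d\theta'. \tag{1}$$
Since $P>0$ has mean $1$ on the circle, the Neumann series converges. It shows that $s=\int_{-Q}^Q\rho$ increases continuously from $0$ to $\infty$ with $Q$. We use $s$ as the parameter and write
$$\langle g\rangle_s=\int_{-Q}^Q g\rho\,d\theta,\qquad \zeta=2\pi\rho(Q),\qquad \kappa(s)=\frac{\pi}{\zeta^2},\qquad \mathcal L=\partial_s^2+\kappa(s)^2\partial_v^2 .$$
For $v\in\mathbb R$ let $m=m(v)=\#\{j\ge0: j\ell<v\}$. Define
$$G_m(\xi)=\frac{t^{m-1}(t-\xi)}{(1-t^{m-1}\xi)(1-t^m\xi)},\qquad f(s,v)=mv-\ell\binom m2+\big\langle\log|G_m(e^{v+i\theta})|\big\rangle_s, \tag{2}$$
$$\sigma(s,r)=\sup_{v\in\mathbb R}\,\big(rv-f(s,v)\big)\qquad(s,r\ge0).$$
Note that $G_0(\xi)=1/(1-\xi)$.

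Let $\mathcal M$ be the set of functions $h$ on $\Omega$ that are nondecreasing in both variables and satisfy $y\le h\le1$. It is compact in $L^1$. Its elements are differentiable a.e. [CC], and $\nabla h$ always means the pointwise gradient.

Call $h\in\mathcal M$ *admissible* if $h_y\in L^2(\Omega)$ and, for a.e. $x$, the function $h(x,\cdot)$ is absolutely continuous with $h(x,0+)=b(x)$. Put $\mathcal E(h)=\int_\Omega\sigma(\nabla h)$ if $h$ is admissible, and $\mathcal E(h)=\infty$ otherwise.

**Theorem 1.** Let $0<t<1$, $q>0$ and $b$ be arbitrary. The functional
$$\mathcal F(h)=\mathcal E(h)-\log q\int_\Omega(1-h)$$
has a unique minimizer $h_*$, and $n^{-2}\log Z_n\to-\mathcal F(h_*)$. The functions $h_n$ satisfy a large deviation principle in $\mathcal M$ with speed $n^2$ and rate $\mathcal F-\mathcal F(h_*)$. In particular, for every $\varepsilon>0$ there is $c>0$ such that $\mathbb P(\|h_n-h_*\|_1>\varepsilon)\le e^{-cn^2}$ for large $n$.

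### 1.4 The arctic curve

Now take $q=1$ and equally spaced exits: $A=p>0$ and $b(x)=x/p$. DWBC is the case $p=1$.

Put $r(s,v)=f_v(s,v)$. We will show that $(s,v)\mapsto(s,r)$ identifies
$$\mathcal D=\{(s,v):0<s<1/p,\ r(s,v)<1\}$$
with the rectangle $\mathcal R=(0,1/p)\times(0,1)$. We will also show that there is a unique $w\in C(\overline{\mathcal R})$ with
$$\mathcal Lw=0\ \text{ in }\mathcal D,\qquad w=ps(1-r)\ \text{ on }\partial\mathcal R. \tag{3}$$
Subscripts on $w$ and $r$ denote derivatives in the variables $(s,v)$.

Define $v_*\in(0,\ell)$ by $e^{v_*}=t+(1-t)\sqrt{1+1/t}$, and let $J_0=(-\infty,0)$ and $J_1=(0,v_*)$. Set
$$W(v)=w_s(0,v),\qquad a(v)=\frac{e^v}{1-e^v}+\mathbf 1_{v>0}\,\frac{1-t^2}{(1-te^v)(1-te^{-v})}. \tag{4}$$

**Theorem 2.** Let $0<t<1$ and $p>0$. The function $W$ is analytic on $(-\infty,v_*)$. Let $\Gamma$ be the curve
$$X(v)=W(v)-\frac{a(v)W'(v)}{a'(v)},\qquad Y(v)=1+\frac{W'(v)}{a'(v)},\qquad v\in J_0\cup J_1, \tag{5}$$
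which is the envelope of the lines $x=W(v)+(1-y)a(v)$.

**(a)** The closure of $\Gamma$ is the graph of a strictly concave function $\gamma:[0,p]\to[0,1]$. It satisfies $\gamma(p)=0$ and $0<\gamma(0)<1$. It touches the south side $y=1$ at $x_0=W(0)\in(0,p)$.

**(b)** $\Gamma$ is the arctic curve. The limit shape is frozen in the two corners:
$$h_*=1\ \text{ on }F_0=\{x>x_0,\ y>\gamma(x)\},\qquad h_*=y\ \text{ on }F_1=\{x<x_0,\ y>\gamma(x)\}.$$
For each $(x,y)$ in $\Omega_{\rm liq}=\{y<\gamma(x)\}$, the function
$$\Phi_{x,y}=1+xs-(1-y)r-w$$
has exactly one critical point in $\mathcal D$, and $h_*(x,y)$ is the critical value. The map $\nabla h_*:\Omega_{\rm liq}\to\mathcal R$ is an analytic diffeomorphism.

**(c)** At $x_0$ the function $\gamma$ is $C^2$ but not $C^3$. Let $\nu$ be the least positive solution of $\langle\cos\nu\theta\rangle_{1/p}=0$. Then $\nu>1$, and $p-X\asymp Y^{\nu/(\nu-1)}$ at the north-east corner. For each $p$, the south-east arc is non-algebraic for all but countably many $t$.

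Write $h^{(p)}$ for this limit shape, extended by $y$ for $x\le0$ and by $1$ for $x\ge p$.

**Corollary 3.** Let $q=1$, and suppose that $1-(A-x)/p\le b(x)\le x/p$ on $(0,A)$. This holds for every exit distribution with density at most $1/p$. Then
$$h^{(p)}(x-A+p,y)\le h_*(x,y)\le h^{(p)}(x,y).$$
In particular, both southern corners contain frozen regions of positive area.

**Comparison with $t=0$.** This paragraph is not used in the proofs. At $t=0$ the formulas give $\zeta=1+s$ and $Q=\pi s/(1+s)$, and $(\pi-Q)w$ is harmonic in $v+iQ$. Problem (3) then yields
$$W(v)=\frac{p+1}{1-e^{(p+1)v}}-\frac1{1-e^v},\qquad \nu=p+1,$$
and (5) becomes the curve of [DK, Theorem 3.2] for $\alpha(u)=pu$. That curve has $\gamma(0)=0$ and is algebraic for integer $p$. The last fraction in (4) equals $1$ at $t=0$, which is the shear phenomenon of [DK]. For $t>0$ the two arcs still come from a single analytic function $W$, but the shear now depends on the tangent line.

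**Scope.** "Frozen" and "arctic curve" refer to the limit shape; I make no claim about individual paths. For general $b$ or $q\neq1$, the limit shape is characterized by Theorem 1 but is not parametrized.

**Methods and credit.** Section 2 uses the $q$-boson Bethe ansatz [BIK, vD, K] and the Yang–Yang convexity argument [YY]. Lemma 4 is a Wronskian relation of the kind familiar for Baxter operators (compare [K, DP]). Section 4 follows the block scheme of [CKP], adapted to unbounded increments. The linearization in Section 5 is the tangent-plane method of Kenyon and Prause [KP], and the nodal count is in the style of [Al].

Endpoint identities like Lemma 6, and a calibration extended along tangent rays (see also [ADPZ]), are used for square ice in [BO]. Here we must also prove the variational principle, compute the surface tension at all slopes, and find the arctic curve.

We use standard elliptic theory: maximum principles, Hopf's lemma, Perron's method and Schauder estimates [GT], and analytic regularity [MN]. Throughout, $(u;t)_k=\prod_{j=0}^{k-1}(1-ut^j)$ and $(t)_k=(t;t)_k$. Every nonzero $t$-binomial coefficient lies in $[1,C_t]$, where $C_t=1/(t)_\infty$.

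## 2. The model on a cylinder

A *state* is a vector $\mathbf m=(m_j)_{j\in\mathbb Z/L}$ of nonnegative integers with sum $N$. A *flux* $e\in\mathbb Z_{\ge0}^{L}$ leads from $\mathbf m$ to $\mathbf m'$ if $m'_j=m_j+e_{j-1}-e_j$. Summing over such fluxes, define
$$\mathbf T(\xi)_{\mathbf m,\mathbf m'}=\sum_e\prod_j\binom{m_j'+e_j}{e_j}_t t^{\binom{e_j}2}\xi^{e_j},\qquad \mathbf E(\xi)_{\mathbf m,\mathbf m'}=\sum_e\prod_j\binom{m_j}{e_j}_t(-\xi)^{e_j}.$$
The matrix $\mathbf T(\xi)$ is the row transfer matrix with an extra factor $\xi$ per horizontal step. It is entire in $\xi$. For $\xi>0$ it is irreducible with positive diagonal, and we write $\Lambda(\xi)$ for its Perron eigenvalue.

**Lemma 4.** $\mathbf E(\xi)\mathbf T(\xi)=I+\xi^Lt^N\,\mathbf E(\xi/t)\mathbf T(t\xi)$.

*Proof.* Fix the initial state $\mathbf m$, the final state $\mathbf m'$, and a flux $(k_j)$ between them. On the left, collect the terms whose two fluxes add up to $(k_j)$. In the last term on the right, collect those whose fluxes add up to $(k_j-1)$. The contributions are $\xi^{\sum k_j}\prod_j g_j$ and $\xi^{\sum k_j}\prod_j g'_j$. With $\mu=m_j$, $\mu'=m'_j$, $k=k_j$ and $l=k_{j-1}$, the two $t$-binomial theorems give
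$$g_j=\sum_{d+e=k}(-1)^d\binom\mu d_t\binom{\mu'+e}e_t t^{\binom e2}=t^{\binom k2}[u^k]\frac{(ut^{1-k};t)_\mu}{(u;t)_{\mu'+1}},$$
$$g'_j=t^\mu\sum_{d+e=k-1}(-1)^dt^{e-d}\binom\mu d_t\binom{\mu'+e}e_t t^{\binom e2}=t^{\mu+\binom k2}[u^{k-1}]\frac{(ut^{-k};t)_\mu}{(u;t)_{\mu'+1}}.$$
Put $c=t^{\mu-k+1}$. Since $\mu'=\mu+l-k$, for $k\ge1$ the two fractions equal
$$\frac{(ut^{1-k};t)_{k-1}}{(uc;t)_l}\qquad\text{and}\qquad\frac{(ut^{-k};t)_k}{(uc/t;t)_{l+1}}.$$

The zero flux contributes $I$ on the left and nothing to the last term.

If some but not all $k_j$ vanish, then $\prod g'_j=0$. Also $l=0<k$ for some $j$. For that $j$ the first fraction is a polynomial of degree $k-1$, so $g_j=0$.

If all $k_j\ge1$, expand the two fractions. Both $(1-t^k)g_j$ and $(1-t^l)g'_j$ equal
$$t^{\binom k2}\sum_{d=0}^{k-1}(-1)^dt^{\binom d2+d(1-k)}c^{k-d}\frac{(t)_k\,(t)_{l+k-1-d}}{(t)_d\,(t)_{k-1-d}\,(t)_{k-d}\,(t)_{l-1}}.$$
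Multiplying around the ring gives $\prod g_j=\prod g'_j$. ∎

**Proposition 5.** If $L\to\infty$ and $N/L\to s>0$, then $L^{-1}\log\Lambda(e^v)\to f(s,v)$ for every $v$. In particular, $f$ is convex in $v$.

*Proof.* **Bethe roots.** Let $\Theta(\theta)=\int_0^\theta P$, so that $e^{i\Theta(\theta)}=(e^{i\theta}-t)/(1-te^{i\theta})$. Consider the equations
$$Z(\theta_j)=2\pi\Big(j-\frac{N+1}2\Big)\quad(1\le j\le N),\qquad Z(\theta)=L\theta+\sum_{i=1}^N\Theta(\theta-\theta_i).$$
They are the critical point equations of a function with Hessian form $L\sum x_j^2+\sum_{i<j}P(\theta_i-\theta_j)(x_i-x_j)^2$. This function is uniformly convex, so there is a unique solution, continuous in $t\in[0,1)$.

Uniqueness gives $\theta_{N+1-j}=-\theta_j$. Since $Z$ increases and $Z(\theta+2\pi)=Z(\theta)+2\pi(L+N)$, we have $-\pi<\theta_1<\dots<\theta_N<\pi$. The distinct numbers $z_j=e^{i\theta_j}$ satisfy
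$$z_j^L=\prod_{i\ne j}\frac{tz_j-z_i}{z_j-tz_i}. \tag{6}$$

**An eigenvector.** For $\lambda\in\mathbb Z^N$ put
$$\psi(\lambda)=\sum_{\pi\in S_N}\prod_iz_{\pi(i)}^{\lambda_i}\prod_{i<j}\frac{z_{\pi(i)}-tz_{\pi(j)}}{z_{\pi(i)}-z_{\pi(j)}}.$$
Then $\psi(0)=(t)_N/(1-t)^N>0$ by [M, III (1.4)]. Pairing the terms that differ by an adjacent transposition gives
$$\psi(\dots,k,k+1,\dots)=t\,\psi(\dots,k+1,k,\dots).$$
Equation (6) gives, term by term,
$$\psi(\lambda_N+L,\lambda_1,\dots,\lambda_{N-1})=\psi(\lambda).$$

Identify a state with the list of its particle positions, $L>\lambda_1\ge\dots\ge\lambda_N\ge0$. With $E(\xi)=\prod_j(1-\xi z_j)$ we have
$$E(\xi)\psi(\lambda)=\sum_{I\subset\{1,\dots,N\}}(-\xi)^{|I|}\psi(\lambda+\mathbf 1_I).$$
Sort $\lambda+\mathbf 1_I$ within each block of equal parts of $\lambda$ using the first relation. This produces the factors $\binom{m_j}{e_j}_t$. Then replace parts equal to $L$ by zeros using the second relation. The result is $\mathbf E(\xi)\psi=E(\xi)\psi$.

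**Positivity.** The matrix $-\mathbf E'(0)$ is nonnegative and irreducible for all $t\in[0,1)$, and $\sum z_j$ is one of its eigenvalues. At $t=0$ we have $\theta_j=2\pi(j-\frac{N+1}2)/(L+N)$, and $\psi$ is a Schur function:
$$\psi(\lambda)=\prod_{i<j}\frac{\sin\big(\pi(\lambda_i-\lambda_j+j-i)/(L+N)\big)}{\sin\big(\pi(j-i)/(L+N)\big)}>0 .$$
The set of $t$ for which $\sum z_j$ is the Perron eigenvalue therefore contains $0$. It is closed by continuity, and open because the Perron eigenvalue is algebraically simple. Hence $\psi>0$ on states for all $t\in[0,1)$.

**The eigenvalue.** By Lemma 4, the Taylor coefficients of $\mathbf T$ are polynomials in those of $\mathbf E$. So $\psi$ is the Perron vector of $\mathbf T(\xi)$, and
$$E(\xi)\Lambda(\xi)=1+\xi^Lt^NE(\xi/t)\Lambda(t\xi).$$
For $\xi=e^v$ with $v\notin\ell\mathbb Z$, iteration gives
$$\Lambda(\xi)=\sum_{k\ge0}\xi^{kL}t^{L\binom k2}\prod_jG_k(\xi z_j).$$
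The ratio of term $k+1$ to term $k$ is
$$\eta^L\prod_j\frac{t-\eta z_j}{1-t\eta z_j},\qquad \eta=t^k\xi .$$
The factors are Blaschke factors, so the ratio has modulus at least $\eta^L$ if $\eta>1$ and at most $\eta^L$ if $\eta<1$. Thus $\Lambda$ is asymptotic to the single term $k=m(v)$.

**The limit.** Let $\mu$ be a subsequential limit of $L^{-1}\sum\delta_{\theta_j}$. Then $Z/L$ converges uniformly to the odd function
$$Z_\infty(\theta)=\theta+\int\Theta(\theta-\theta')\,d\mu(\theta'),$$
which satisfies $Z_\infty'\ge1$ and $Z_\infty(\pi)=\pi(1+s)$. By the equations for the roots, $Z_\infty$ pushes $\mu$ forward to $(2\pi)^{-1}$ times Lebesgue measure on $[-\pi s,\pi s]$. So $\mu$ has density $Z'_\infty/2\pi$ on an interval $[-Q,Q]$ with $Q<\pi$. This density solves (1) and has mass $s$, which determines it.

This proves the claim for $v\notin\ell\mathbb Z$. The function $f$ is continuous on $[0,\infty)\times\mathbb R$, because $|G_{m+1}|=|G_m|$ on $|\xi|=t^{-m}$ and the singularities are logarithmic. Finally, $\log\Lambda(e^v)=\lim_M M^{-1}\log(\mathbf T(e^v)^M)_{\mathbf m,\mathbf m}$ is convex in $v$, so the convergence extends to all $v$. ∎

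## 3. The surface tension

Let $\mathcal K$ be the operator with kernel $P(\theta-\theta')/2\pi$ on $[-Q,Q]$. Write $\tilde g=(1-\mathcal K)^{-1}g$ and $g^\sharp=\tilde g(Q)$. Thus $\tilde1=2\pi\rho$ and $1^\sharp=\zeta$. Rescaling the interval to $[-1,1]$ shows that $\rho$, $\zeta$ and $s$ are analytic in $(Q,t)$, including at $Q=0$.

**Lemma 6.** We have $dQ/ds=\kappa$. For smooth even $g$,
$$\zeta\,(g')^\sharp=\pi\langle g''\rangle_s,\qquad \partial_s^2\langle g\rangle_s=\kappa^2\langle g''\rangle_s .$$

*Proof.* Let $R_\pm=(1-\mathcal K)^{-1}P(\cdot\mp Q)/2\pi$. For any smooth $g$, differentiate $\tilde g=g+\mathcal K\tilde g$, integrating by parts for the $\theta$-derivative. This gives
$$\partial_Q\tilde g=\tilde g(Q)R_++\tilde g(-Q)R_-,\qquad \partial_\theta\tilde g=\widetilde{g'}-\tilde g(Q)R_++\tilde g(-Q)R_- .$$
Hence $\partial_Qg^\sharp=(g')^\sharp+2R_-(Q)\tilde g(-Q)$. Taking $g=1$ gives $2R_-(Q)=\partial_Q\zeta/\zeta$. For even $g$ it follows that
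$$\partial_Q(g^\sharp/\zeta)=(g')^\sharp/\zeta,\qquad \partial_Q\big(\zeta(g')^\sharp\big)=\zeta(g'')^\sharp . \tag{7}$$

By the symmetry of $\mathcal K$, $\langle g\rangle_s=\frac1{2\pi}\int\tilde g$ and $\int R_\pm=\zeta-1$. So $\partial_Q\langle g\rangle_s=\zeta g^\sharp/\pi$ for even $g$. The case $g=1$ gives $ds/dQ=1/\kappa$, and therefore $\partial_s\langle g\rangle_s=g^\sharp/\zeta$.

Integrating the second identity in (7) from $Q=0$ gives $\zeta(g')^\sharp=\pi\langle g''\rangle_s$. The first identity then gives $\partial_s^2\langle g\rangle_s=\kappa(g')^\sharp/\zeta=\kappa^2\langle g''\rangle_s$. ∎

Let $\sigma_0(r)$ be the piecewise linear interpolation of $\ell\binom r2$ between nonnegative integers. It is the Legendre transform of $f(0,v)=\max_m\big(mv-\ell\binom m2\big)$.

**Proposition 7.**

1. For $s>0$, $f$ is analytic, $\mathcal Lf=0$ and $f_{vv}>0$. The map $(s,v)\mapsto(s,r)$, with $r=f_v$, is a diffeomorphism onto $(0,\infty)^2$.
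2. On $[0,\infty)^2$, $\sigma$ is convex and nonincreasing in $s$. It satisfies $\sigma_0(r)-C\le\sigma(s,r)\le\sigma_0(r)$, and $\sigma=\sigma_0$ on both axes.
3. In the open quadrant, $\sigma$ is analytic and strictly convex, with $\nabla\sigma=(-f_s,v)$ and $\det D^2\sigma=\kappa(s)^2$.
4. $\sigma$ has no subgradient at $(0,r)$ if $r\notin\mathbb Z$.
5. $r_v/s\to\infty$ as $(s,v)\to(0,0)$.

*Proof.* The diagonal entries of $\mathbf T(e^v)$ are at least $e^{Lf(0,v)}$. Its row sums are at most $\big(C_t\sum_k t^{\binom k2}e^{kv}\big)^L$, and this Gaussian series is at most a constant times its largest term. Hence
$$f(0,v)\le f(s,v)\le f(0,v)+C. \tag{8}$$

(1) Off the lines $v=m\ell$, $m\ge0$, the integrand in (2) is harmonic in $(v,\theta)$ and even in $\theta$. So $\mathcal Lf=0$ there by Lemma 6.

Across the line $v=m\ell$, the jump of $f_v$ has three parts:

- the polynomial term contributes $1$;
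- the Blaschke factor $G_{m+1}/G_m$ contributes $\langle P\rangle_s$;
- the term $-\log|1-t^me^{v+i\theta}|$ contributes $-2\pi\rho(0)$, by the Poisson kernel limit.

By equation (1) the total is zero. The one-sided limits are locally uniform in $s>0$. So $f$ is a distributional solution on the whole half-plane $s>0$, and is therefore analytic.

The function $f_{vv}$ is a nonnegative solution, and it is not identically zero by (8). Hence it is positive. Finally, $f\to0$ as $v\to-\infty$ and $f$ is superlinear as $v\to+\infty$. So $f_v$ has range $(0,\infty)$.

(2) By part 1, $f$ is concave in $s$, so $\sigma$ is a supremum of convex functions. The bounds follow from (8), and $\sigma(s,0)=-\inf_vf=0$. A convex function of $s\ge0$ that is bounded above is nonincreasing.

(3) Differentiating the Legendre transform gives $\nabla\sigma=(-f_s,v)$, $\sigma_{rr}=1/f_{vv}$ and $\det D^2\sigma=-f_{ss}/f_{vv}=\kappa^2$.

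(4) Suppose $(u,v)$ is a subgradient at $(0,r)$ with $m<r<m+1$. Then $v=m\ell$ and $f(s,m\ell)\le f(0,m\ell)-us$. But (2) gives $f(s,m\ell)-f(0,m\ell)=s\log(1/s)+O(s)$.

(5) For small $v\neq0$, the integrand $g$ in (2) satisfies $-g_\theta=\theta/(v^2+\theta^2)+O(|\theta|)$. Since $g_\theta$ is odd, $\mathcal Kg_\theta=O(\int|\theta g_\theta|)=O(Q)$. By Lemma 6,
$$r_v=-\langle g_{\theta\theta}\rangle_s=-\frac\zeta\pi(g_\theta)^\sharp=\frac\zeta\pi\Big(\frac Q{v^2+Q^2}+O(Q)\Big).$$
This extends to $v=0$ by continuity, and $Q\sim\pi s$. ∎

## 4. Proof of Theorem 1

### 4.1 Local estimates

The partition function of a block of vertices is the total weight of its fillings with given boundary heights. A *tile* of slope $(N/L,R/M)$ is an $L\times M$ block whose boundary heights satisfy $H(L,k)=H(0,k)+N$ and $H(i,M)=H(i,0)+R$.

**Lemma 8.** Let $\varepsilon>0$.

(a) For $s,r\ge0$ there is $\delta>0$ with the following property. For large $M$, every $M\times M$ block whose boundary heights are within $\delta M$ of an affine function of gradient $(s,r)$ has partition function at most $e^{-M^2(\sigma(s,r)-\varepsilon)}$.

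(b) For $s,r>0$ there is a tile with slope within $\varepsilon$ of $(s,r)$ in each coordinate, and with partition function at least $e^{-LM(\sigma(s,r)+\varepsilon)}$.

*Proof.* (a) Put
$$L=M+1,\quad N=\lceil(s+2\delta)M\rceil,\quad R=\lceil(r+2\delta)M\rceil,\quad M'=M+\lceil4\delta M\rceil+1 .$$
Extend each filling to an $L\times M'$ tile by
$$H(i,M+k)=\min\{H(i,M)+k,\ H(i,0)+R\},\qquad H(L,k)=H(0,k)+N .$$
The extension is monotone. The new rows have $n_E\le1$, so they have weight at least $1$. In the remaining part of the new column, each $n_E$ is at most $r+2\delta M$ and their sum is at most $R$. So the partition function $Z$ satisfies, for every $v$,
$$Z\,t^{R(r+2\delta M)/2}e^{vLR}\le(\mathbf T(e^v)^{M'})_{\mathbf m,\mathbf m}\le\Lambda(e^v)^{M'},$$
where $\mathbf m$ is the state along the top of the tile. Choose $v$ with $rv-f(s,v)>\sigma(s,r)-\varepsilon/2$. Then take $\delta$ small, and apply Proposition 5 and the continuity of $f$.

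(b) Choose $v$ with $f_v(s,v)=r$. Take $L$ large, $N=\lfloor sL\rfloor$, and any state $\mathbf m$. Write
$$(\mathbf T(e^v)^M)_{\mathbf m,\mathbf m}=\sum_Re^{vLR}Z_R,$$
where $R$ is the total flux through a column of horizontal edges. It is the same for all columns. As $M\to\infty$, the sum is asymptotic to a positive multiple of $\Lambda(e^v)^M$.

For $\eta>0$, the terms with $\pm(R/M-r)>\varepsilon'$ sum to at most $\Lambda(e^{v\pm\eta})^Me^{-LM\eta(\pm r+\varepsilon')}$. If $\eta$ is small and $L$ is large, this is exponentially smaller than $\Lambda(e^v)^M$, because $f_v(s,v)=r$. So some $R$ with $|R/M-r|\le\varepsilon'$ has $Z_R\ge c\,\Lambda(e^v)^Me^{-vLR}/M$, with $c$ independent of $M$.

Fixing the occupations in one column of horizontal edges loses at most a factor $2^{R+M}$ and produces a tile. Take $\varepsilon'$ small, then $L$ large, then $M$ large. ∎

### 4.2 Smoothing

Take $b$ left-continuous, with $b=0$ on $(-\infty,0]$ and $b=1$ on $(A,\infty)$. Extend an admissible $h$ by $1$ to the east and south of $\Omega$. Let $h^\varepsilon(z)$ be the average of $h(z+z')$ against a smooth probability density supported in $[\varepsilon,2\varepsilon]^2$. For $K\ge1$ define the closed set
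$$S=\{(x,y)\in\overline\Omega:\ h^\varepsilon(x,y)\ge b(x-\varepsilon)+Ky\}.$$

**Lemma 9.** The function $h^\varepsilon$ is smooth and monotone. It satisfies $h^\varepsilon\ge\max(y,b(x+\varepsilon))$ on $\overline\Omega$, and $h^\varepsilon\to h$ a.e. Moreover,
$$\limsup_{\varepsilon\to0}\mathcal E_0(h^\varepsilon)\le\mathcal E(h),\qquad \lim_{K\to\infty}\limsup_{\varepsilon\to0}K^2|S|=0,$$
where $\mathcal E_0(g)=\int_\Omega\sigma(\nabla g)$ with no boundary condition imposed.

*Proof.* The first assertions are immediate. The derivative $h^\varepsilon_y$ is the average of $h_y$, and $h^\varepsilon_x$ is at least the average of the pointwise derivative $h_x$. Since $\sigma$ is convex and nonincreasing in $s$, $\sigma(\nabla h^\varepsilon)$ is at most the average of $\sigma(\nabla h)\in L^1$. This gives the energy bound.

Next, $\limsup_\varepsilon|S|\le|\{h-b\ge Ky\}|$. Hardy's inequality gives $(h-b)/y\in L^2(\Omega)$, so this measure is $o(K^{-2})$. ∎

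### 4.3 Large deviations

Let $Z_n(h,\eta)$ be the total weight of the configurations with $\|h_n-h\|_1<\eta$. We claim that for every $h\in\mathcal M$,
$$\lim_{\eta\to0}\limsup_{n}\frac{\log Z_n(h,\eta)}{n^2}=\lim_{\eta\to0}\liminf_{n}\frac{\log Z_n(h,\eta)}{n^2}=-\mathcal E(h). \tag{9}$$

**Upper bound.** A configuration is determined by its numbers $n_E$, and each vertex has weight at most $C_tt^{\binom{n_E}2}$. This has two consequences:

- summing over the occupations at any $V$ vertices costs at most a factor $e^{CV}$;
- the configurations with $\sum n_E^2>Kn^2$ have total weight at most $e^{(C-cK)n^2}$.

By weak compactness in $L^2$, any subsequential limit of configurations with $\sum n_E^2\le Kn^2$ is admissible. This proves (9) when $h$ is not admissible.

Let $h$ be admissible and $\varepsilon>0$. Almost every point is both a point of differentiability of $h$ and a Lebesgue point of $\sigma(\nabla h)$. By Vitali's theorem, we can cover all but area $\varepsilon$ of $\Omega$ by finitely many disjoint squares $B$, centered at such points $z_B$, with two properties:

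- $\int_B\sigma(\nabla h)\le|B|\,(\sigma(\nabla h(z_B))+\varepsilon)$;
- on the doubled square, $h$ is within $\frac12\delta_B\operatorname{side}(B)$ of its tangent plane at $z_B$, where $\delta_B$ is given by Lemma 8(a).

A monotone function close enough to $h$ in $L^1$ is then within $\frac34\delta_B\operatorname{side}(B)$ of that plane throughout $B$. There are $e^{O(n\log n)}$ choices of heights on the boundaries of the squares. So the first limit in (9) is at most $-\int_{\bigcup B}\sigma(\nabla h)+C\varepsilon$. Let $\varepsilon\to0$.

**Lower bound.** Let $h$ be admissible, and fix $K$ and $\varepsilon$. Put $\widehat H(0,k)=k$ and, for $i\ge1$,
$$\widehat H(i,k)=\min\Big\{\max\big(nh^\varepsilon(\tfrac in,\tfrac kn),\,b_n(i)\big),\ b_n(i)+Kk\Big\}.$$
This function is monotone and has the prescribed boundary values. So $H_\omega=\lfloor\widehat H+\omega\rfloor$ is a configuration for each $\omega\in[0,1)$.

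Uniformly in $i$,
$$b(i/n-\varepsilon)-o(1)\le b_n(i)/n\le b(i/n+\varepsilon)+o(1).$$
Hence, for large $n$, the minimum is attained by its first argument outside any fixed neighborhood of $S$. Also $\widehat H=nh^\varepsilon$ on any fixed compact subset of the open set
$$U=\{z\in\Omega:h^\varepsilon_x>0,\ h^\varepsilon_y>0\}\setminus S,$$
because $h^\varepsilon(x,y)>h^\varepsilon(x,0)\ge b(x+\varepsilon)$ there.

*Inserting tiles.* Fix a small $\delta>0$. Below, $C_1$ may depend on $\varepsilon$ but not on $\delta$. Cover all but area $\delta$ of $U$ by finitely many disjoint closed squares $B\subset U$. Choose them so that on each $B$, $\nabla h^\varepsilon$ is within $\delta c$ of its value $(s,r)$ at the center, where $c=\frac12\min(s,r,1)$.

For each $B$ take a tile from Lemma 8(b) with accuracy $\delta c$. It has at most $2^{L(R+M)}$ fillings. So its heaviest filling has weight at least $e^{-C_1LM}$, and hence satisfies $\sum n_E^2\le C_1LM$. Repeat this filling periodically to obtain a height function $H^{\rm per}$ with
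$$|H^{\rm per}-nh^\varepsilon|\le2\delta c\,n\operatorname{side}(B)+O(1)\quad\text{on }nB.$$

Let $d$ be the lattice distance to the boundary of $nB$. Inside $nB$, replace $H_\omega$ by the median of
$$\lfloor nh^\varepsilon+\omega-cd\rfloor,\qquad H^{\rm per},\qquad\lfloor nh^\varepsilon+\omega+cd\rfloor .$$
All three functions are monotone, so the median is too. It equals $H_\omega$ on the boundary of $nB$. It equals $H^{\rm per}$ outside a collar of width $3\delta n\operatorname{side}(B)$.

Each increment of the median is at most the largest of the three corresponding increments. So the collar has weight at least $e^{-C_1\delta|B|n^2}$. The complete tiles in the inner square can be refilled independently. Thus the fillings of $nB$ obtained in this way have total weight at least
$$\exp\Big(-n^2\int_B\big(\sigma(\nabla h^\varepsilon)+C_1\delta\big)\Big).$$

*The remaining vertices.* For uniform $\omega$, a vertical increment $u$ of $\widehat H$ is rounded to $n_E\in\{\lfloor u\rfloor,\lceil u\rceil\}$ with mean $u$. So the mean of $\ell\binom{n_E}2$ is $\sigma_0(u)$. The increment $u$ is at most the larger of $K$ and the increment of $nh^\varepsilon$, and away from $S$ it is at most the latter. Therefore, for some $\omega$, the vertices outside the squares have weight at least
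$$\exp\Big(-n^2\Big[\int_{\Omega\setminus\bigcup B}\sigma_0(h_y^\varepsilon)+\sigma_0(K)|S|+o(1)\Big]\Big).$$

By Proposition 7(2), $\sigma_0(h^\varepsilon_y)=\sigma(\nabla h^\varepsilon)$ outside $U\cup S$, and the two differ by at most $C$ everywhere. So the configurations constructed have total weight at least
$$\exp\big(-n^2[\mathcal E_0(h^\varepsilon)+CK^2|S|+C_1\delta+o(1)]\big).$$
They all satisfy $\|h_n-h^\varepsilon\|_1\le|S|+C_1\delta+o(1)$. Let $\delta\to0$, then $\varepsilon\to0$, then $K\to\infty$. By Lemma 9, this completes the proof of (9).

Formula (9) shows that $\mathcal E$ is lower semicontinuous. It is finite at the admissible function
$$h^0=1-(1-y)(1-b(x))(1-xy/A).$$
Since $\mathcal M$ is compact and $\mathrm{Area}=n^3\big(\int_\Omega(1-h_n)+o(1)\big)$, formula (9) gives all of Theorem 1 except uniqueness.

### 4.4 Uniqueness

Let $h_1,h_2$ be minimizers. By convexity, $\bar h=(h_1+h_2)/2$ is a minimizer, and $\sigma$ is affine on the segment $[\nabla h_1,\nabla h_2]$ at almost every point.

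Let $D=\{\partial_yh_1\neq\partial_yh_2\}$. By Proposition 7(2,3), at a.e. point of $D$ this segment lies in some $\{0\}\times[m,m+1]$. So $\nabla\bar h=(0,r)$ with $r\notin\mathbb Z$. Also $b(x)<1$ a.e. on $D$, so $\nabla h^0$ lies in the open quadrant there.

Consider the quotients
$$\eta^{-1}\big[\sigma\big((1-\eta)\nabla\bar h+\eta\nabla h^0\big)-\sigma(\nabla\bar h)\big].$$
They are integrable at $\eta=1$ and decrease as $\eta\downarrow0$. At a point where a convex function has no subgradient, its directional derivative toward any interior point of its domain is $-\infty$ [R, Theorem 23.3]. So by Proposition 7(4), the quotients tend to $-\infty$ on $D$.

If $|D|>0$, monotone convergence gives $\mathcal F((1-\eta)\bar h+\eta h^0)<\mathcal F(\bar h)$ for small $\eta$, a contradiction. So $\partial_yh_1=\partial_yh_2$ a.e. Integrating from $y=0$ gives $h_1=h_2$. ∎

## 5. Proof of Theorem 2 and Corollary 3

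### 5.1 The Dirichlet problem

By Proposition 7(1), $\mathcal D$ is identified with $\mathcal R$, and $\mathcal L$ annihilates $1$, $s$ and $r$. The subsolution $\max(0,ps-r)$ and the supersolution $\min(ps,1-r)$ both equal $ps(1-r)$ on $\partial\mathcal R$. Perron's method and the maximum principle give a unique solution of (3), and
$$\max(0,ps-r)\le w\le\min(ps,1-r). \tag{10}$$

Near a point $(0,v)$ with $v<\ell$ and $v\ne0$, formula (2) extends analytically across $s=0$ and gives
$$r=m(v)+s\,a(v)+O(s^2),\qquad a(v)=\partial_v\log|G_{m(v)}(e^v)|=\partial_vf_s(0,v). \tag{11}$$
This $a$ is the function in (4).

The functions $|G_0|=1/(1-\xi)$ on $(0,1)$ and $|G_1|=\frac{\xi-t}{(\xi-1)(1-t\xi)}$ on $(1,1/t)$ have Laurent series with positive coefficients. So they are strictly log-convex in $v$, and $a'>0$. On $(0,\ell)$ the equation $a=0$ reads $t\xi^2-2t^2\xi+t^2+t-1=0$, with root $\xi=e^{v_*}$. Thus $a$ increases from $0$ to $\infty$ on $J_0$, and from $-\infty$ to $0$ on $J_1$.

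By the implicit function theorem applied to $(r-1)/s$, the curve $\{r=1\}$ is analytic up to its endpoint $(0,v_*)$ and meets $s=0$ transversally. By (10), $w$ vanishes continuously on $\{0\}\times(-\infty,v_*)$. So $w$ extends analytically across this half-line, and $W$ is analytic.

### 5.2 Critical points

A point of $\mathcal D$ is critical for $\Phi=\Phi_{x,y}$ exactly when $(x,y)$ is its image under the map $\Psi=(X,Y)$ given by
$$Y=1+\frac{w_v}{r_v},\qquad X=w_s+(1-Y)r_s .$$
By (11), $\Psi$ extends continuously to $\{0\}\times(J_0\cup J_1)$, where it is given by (5).

The function $\Phi$ is a nonconstant solution of $\mathcal L\Phi=0$. It is continuous on $\overline{\mathcal R}$ and affine on each side. At the corners $(s,r)=(0,0),(0,1),(1/p,1),(1/p,0)$ it takes the values
$$1,\qquad y,\qquad y+x/p,\qquad x/p .$$
For any $c$, **every component of $\{\Phi\ne c\}\subset\overline{\mathcal R}$ contains a corner**. Indeed, the component meets a side by the maximum principle, and $\Phi$ is affine on that side.

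**Lemma 10.** The map $\Psi$ is a diffeomorphism from $\mathcal D$ onto an open subset of $\Omega$. Every critical value $c$ of $\Phi_{x,y}$ satisfies
$$\max(y,x/p)<c<\min(1,y+x/p). \tag{12}$$
Moreover, $Y'(v)\ne0$ on $J_0\cup J_1$.

*Proof.* Suppose $\Phi-c$ vanishes to order $k\ge2$ at $z\in\mathcal D$. After a linear change of variables, its leading Taylor term is harmonic. So there are $2k$ short rays from $z$ on which $\Phi-c$ has alternating signs.

These rays lie in different components. Otherwise, join two rays of the same sign inside their component and inside $\mathcal R$. This gives a Jordan curve through $z$ that encloses a ray of the opposite sign, contrary to the maximum principle.

Hence $k=2$. The Hessian at $z$ is then nondegenerate, so $\Psi$ is a local diffeomorphism. Also, the four corners lie in four different components, so the signs of $\Phi-c$ at the corners alternate. The first and third corner values have the larger sum, so they are the two that exceed $c$. This gives (12), which forces $(x,y)\in\Omega$.

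Suppose $\Phi_{x,y}$ has two critical points $z_1\ne z_2$. Both persist as $(x,y)$ varies, and their critical values have the different gradients $(s_1,r_1)$ and $(s_2,r_2)$. So we may assume that the values satisfy $c_1<c_2$. The two high corners are joined through $z_2$ inside $\{\Phi\ge c_2\}$. But they lie in different components of $\{\Phi>c_1\}$. This contradiction shows that $\Psi$ is injective.

Finally, let $v_0\in J_0\cup J_1$ and $(x,y)=\Psi(0,v_0)$. Near $v_0$, $\Phi(0,v)$ equals a corner value $c\in\{1,y\}$. Since $\kappa(0)=\pi$, the leading Taylor term of $\Phi-c$ is a multiple of $\operatorname{Im}(v-v_0+i\pi s)^k$.

As before, this gives $k$ different components. Only three corners are available, so $k\le3$. Therefore
$$\Phi_s(0,v)=x-(1-y)a(v)-W(v)$$
vanishes to order at most $2$ at $v_0$. By (5) it vanishes to order at least $2$, so $W''+(1-Y)a''\neq0$. Differentiating $W'+(1-Y)a'=0$ shows that this quantity equals $Y'a'$. ∎

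### 5.3 Boundary behavior

Apart from $\{0\}\times(J_0\cup J_1)$, the boundary of $\mathcal D$ has the five parts treated below. We write $\varrho$ for the distance to the corner under discussion.

**(i) The open sides $s=1/p$ and $r=1$.** The function $w$ is smooth up to these sides, and $dw=X\,ds-(1-Y)\,dr$. The boundary data give $Y=0$ on the first side and $X=0$ on the second.

**(ii) The corner $(s,r)=(1/p,1)$.** The solution $\phi=1-r-w\ge0$ vanishes on both adjacent sides. Make a linear change of $(s,r)$ so that the operator becomes the Laplacian at the corner. The domain is then locally a sector of angle less than $\pi$.

For $1<\beta<\beta'$ close to $1$, the function $\varrho^\beta\cos\beta'\vartheta$ is a positive supersolution near the vertex, where $\vartheta$ is measured from the bisector. So $\phi=O(\varrho^\beta)$, and rescaled Schauder estimates give $\nabla\phi\to0$. Since $d\phi=-X\,ds-Y\,dr$, we get $\Psi\to(0,0)$.

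**(iii) The point $(s,v)=(0,0)$.** Here $w_v=O(s)$, so $Y\to1$ by Proposition 7(5). Along $\Gamma$ we have $1-Y=O(v^2)$ and $a=O(1/|v|)$, so $X\to W(0)=x_0$.

**(iv) The corner $(s,v)=(0,v_*)$.** By (10) and (11), $0\le w\le1-r=O(\varrho^2)$. Rescaled Schauder estimates give $\nabla w\to0$. Since $r_s\to0$ and $0<Y<1$, it follows that $X\to0$. Also $W\to0$.

The positive solutions $\phi$ and $1-r$ vanish on both sides of this corner. Hopf's lemma gives $\phi\ge c(1-r)$ on a small circular arc around it, for some $c>0$. The maximum principle extends this inequality inside the arc. Thus $W\le-(1-c)a$ near $v_*$.

On $J_1$ the function $Y$ is monotone, so it has a limit at $v_*$. By l'Hôpital's rule,
$$\lim_{v\uparrow v_*}(1-Y)=\lim(-W'/a')=\lim(-W/a)\le1-c .$$

**(v) The end $v\to-\infty$.** Put $c_\lambda(s)=\langle\cos\lambda\theta\rangle_s$. By Lemma 6,
$$c_\lambda''=-\lambda^2\kappa^2c_\lambda,\qquad c_\lambda(0)=0,\qquad c'_\lambda(0)=1.$$
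So $\nu^2$ is the lowest Dirichlet eigenvalue of $-\kappa^{-2}\partial_s^2$ on $[0,1/p]$, and $c_\nu>0$ inside this interval.

For $v<0$ we have $r=\sum_{j\ge1}e^{jv}c_j(s)$ with $|c_j|\le s$. Since $r>0$, we get $c_1\ge0$ for all $s$. The differential equation excludes double zeros, so $c_1>0$ for all $s>0$. Sturm comparison now gives $\nu>1$. It also follows that $r_v\ge c\,se^v$ for very negative $v$ and $s\le1/p$. Moreover $r_s=O(e^v)$ there, by (2).

The function $\chi=w+r-ps$ is a positive solution with $\chi\le r$. For very negative $v$ it vanishes at $s=0$ and at $s=1/p$. Hopf's lemma on one cross-section, and the maximum principle on the half-strip beyond it, give $\chi\asymp e^{\nu v}c_\nu(s)$. Schauder estimates then give $\chi_s=O(e^{\nu v})$ and $\chi_v=O(se^{\nu v})$. Therefore
$$Y=\chi_v/r_v\to0,\qquad X=p+\chi_s-Yr_s\to p,\qquad W+a-p=\chi_s(0,v)\asymp e^{\nu v}. \tag{13}$$

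**Proof of (a).** On $\Gamma$ we have $Y\le1$ and $Y'\neq0$, and $Y\to1$ as $v\to0$. So $Y'>0$ on $J_0$ and $Y'<0$ on $J_1$. Hence $X'=-aY'<0$ on both intervals.

By (iii)–(v), $X$ decreases from $p$ through $x_0$ to $0$ as $v$ increases. Meanwhile $dY/dX=-1/a$ increases strictly from $-\infty$ through $0$ to $+\infty$. So the closure of $\Gamma$ is a strictly concave graph. The values of $\gamma$ follow from (iii)–(v). ∎

### 5.4 Proof of (b)

The set $\Psi(\mathcal D)$ is open and connected. It is disjoint from $\Gamma$, because $\Psi$ is a homeomorphism onto its image and the points of $\Gamma$ are limits along sequences leaving $\mathcal D$. By (i)–(v), its boundary inside $\Omega$ is exactly $\Gamma$. So it is the component of $\Omega\setminus\Gamma$ adjacent to both arcs, which is $\Omega_{\rm liq}$.

Let $h$ be the function described in (b). It extends continuously across $\Gamma$. In $\Omega_{\rm liq}$ its gradient is the value of $(s,r)$ at the critical point. Thus $h$ is monotone and Lipschitz. By (12) and its values on $F_0$ and $F_1$, it equals $x/p$ on the north side, $y$ on the west side, and $1$ on the other two sides. It remains to show that $h$ minimizes $\mathcal E$.

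**A divergence-free subgradient.** In $\Omega_{\rm liq}$ put $(s,v)=\Psi^{-1}(x,y)$. In $F_m$ put $s=0$, and let $v\in J_m$ solve
$$x=W(v)+(1-y)a(v),\qquad Y(v)<y .$$
On this range of $v$, the right side has derivative $(Y(v)-y)a'(v)<0$. For $m=0$ it decreases from $p$ to the abscissa of the arc at height $y$. For $m=1$ it decreases from the abscissa of the arc to $0$. So $v$ exists, is unique, and is smooth in $F_m$. The pair $(s,v)$ extends continuously across $\Gamma$.

Define the continuous field $\mathbf n=(-f_s(s,v),\,v)$ on $\Omega$. Everywhere $\nabla h=(s,f_v(s,v))$. Concavity of $f$ in $s$ gives
$$\sigma(s',r')\ge r'v-f(s',v)\ge r'v-f(s,v)-f_s(s,v)(s'-s),$$
with equality at $(s',r')=\nabla h$. So $\mathbf n$ is a subgradient of $\sigma$ at $\nabla h$.

In $F_m$, the function $v$ is constant along the tangent lines, so $v_y=a\,v_x$. By (11), $\operatorname{div}\mathbf n=-a\,v_x+v_y=0$.

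For $\Omega_{\rm liq}$, define a linear operation on 1-forms by $*ds=dv$ and $*dv=-\kappa^2ds$. Then $*dw$ is closed, since $\mathcal Lw=0$. Also $*dr=df_s$, since $\mathcal Lf=0$. Applying $d*$ to $dw=x\,ds-(1-y)\,dr$ gives
$$dx\wedge dv+dy\wedge df_s=0,$$
which says that $\operatorname{div}\mathbf n=0$.

Since $\mathbf n$ is continuous across the smooth arcs of $\Gamma$, it is weakly divergence-free on $\Omega$. Therefore
$$\mathcal E(g)-\mathcal E(h)\ge\int_\Omega\mathbf n\cdot\nabla(g-h)=0 \tag{14}$$
for every monotone Lipschitz $g$ that equals $h$ near $\partial\Omega$.

**General competitors.** Suppose first that $g$ is monotone and Lipschitz and equals $h$ on $\partial\Omega$. Apply (14) to the median of $g-\eta$, $h$ and $g+\eta$. Its gradient is a.e. $\nabla g$ on $\{|g-h|>\eta\}$ and $\nabla h$ elsewhere. Letting $\eta\to0$ gives $\mathcal E(g)\ge\mathcal E(h)$.

Now let $g$ be any admissible function, and let $K\ge\max(1,1/p)$. The function
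$$\hat g=\min\big(g^\varepsilon,\ x/p+Ky,\ y+Kx\big)$$
is monotone and Lipschitz, and it equals $h$ on $\partial\Omega$. It differs from $g^\varepsilon$ only on $S\cup\{x\le1/K\}$, where $S$ is the set of Lemma 9 for $g$. Since $\sigma(K,1)\le0$ and $\sigma\ge-C$,
$$\mathcal E(h)\le\mathcal E(\hat g)\le\mathcal E_0(g^\varepsilon)+CK^2|S|+C/K .$$
Lemma 9 gives $\mathcal E(h)\le\mathcal E(g)$. By Theorem 1, $h=h_*$. ∎

### 5.5 Proof of (c)

The function $-w_v=(1-Y)r_v$ is a positive solution that vanishes at $s=0$. Hopf's lemma gives $W'(0)<0$.

Put $\tau=1/a(v)$. The tangent lines are $1-y=\tau(x-W)$, so the Legendre transform of $1-\gamma$ is $\tau\mapsto\tau W(v(\tau))$. By (4),
$$\tau=-v+\Big(\frac12-\mathbf 1_{v>0}\frac{1+t}{1-t}\Big)v^2+O(v^3).$$
So this transform is $C^2$ at $0$, with second derivative $-2W'(0)>0$, and its third derivative has a nonzero jump. Hence $\gamma$ is $C^2$ but not $C^3$ at $x_0$.

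On the south-east arc, $p-X$ is a convex function of $Y$ with derivative $a$. Its Legendre transform is $aY-(p-X)=W+a-p$. By (13), this is $\asymp a^\nu$ as $a\to0$. Transforming back gives $p-X\asymp Y^{\nu/(\nu-1)}$.

Being a simple eigenvalue, $\nu^2$ is analytic in $t\in(0,1)$. As $t\to1$, the kernel $P/2\pi$ is an approximate identity. The Neumann series for (1) then shows that $s\to\infty$ for each fixed $Q>0$. So the value of $Q$ at $s=1/p$ tends to $0$, and $\nu\ge\pi/(2Q)\to\infty$.

Thus $\nu$ is a nonconstant analytic function of $t$, and it is rational for only countably many $t$. By Puiseux's theorem, an algebraic arc has a rational exponent. ∎

### 5.6 Proof of Corollary 3

The hypothesis implies $p\le A$. For $g\in\mathcal M$, almost everywhere,
$$\sigma(\nabla\max(h_*,g))+\sigma(\nabla\min(h_*,g))=\sigma(\nabla h_*)+\sigma(\nabla g).$$

Take $g=h^{(p)}$. Then $\min(h_*,g)$ is admissible for $b$. The function $\max(h_*,g)$ equals $1$ for $x\ge p$, and on $x<p$ it is admissible for equal spacing. Since $\sigma(0,0)=0$, the identity forces both functions to be minimizers of their problems. Uniqueness gives $h_*\le h^{(p)}$.

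For the lower bound take $g=h^{(p)}(x-A+p,y)$. Now $\max(h_*,g)$ is admissible for $b$. The function $\min(h_*,g)$ equals $y$ for $x\le A-p$, and on $x>A-p$ it is a translate of an admissible function for equal spacing. Since $\sigma(0,1)=0$, the same argument gives $h_*\ge g$. ∎
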